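\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbf L}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tv}{\operatorname{Tot.Var.}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{\bf Unique Solutions to the Euler Equations of Gas Dynamics with Large Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the $3\times3$ Euler equations for a polytropic gas in one space dimension, with adiabatic exponent $\gamma>\gamma_*\approx1.015$. We prove that a bounded entropy solution which stays away from vacuum, and has finite total variation at each time, is uniquely determined by its initial data. The total variation and the strength of the waves can be arbitrarily large. Uniqueness holds among all bounded entropy solutions away from vacuum whose profiles have one-sided limits at almost every time. No solution is assumed to lie in the domain of a semigroup, or to satisfy a tame variation condition.
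\end{abstract}

\section{Introduction}

In Lagrangian coordinates, the one-dimensional motion of a polytropic gas is described by the Cauchy problem
\begin{equation}\label{eu}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad E_t+(pu)_x=0,
\end{equation}
\begin{equation}\label{id}
(v,u,E)(0,x)=\bar U(x).
\end{equation}
Here $v$ is the specific volume, $u$ the velocity, $e=E-u^2/2$ the internal energy, and $p=(\gamma-1)e/v$ the pressure. We write the system as $U_t+f(U)_x=0$, where $U=(v,u,E)$ ranges in the convex set $\Omega=\{v>0,\ e>0\}$. The physical entropy is $S=\ln e+(\gamma-1)\ln v$.

For data with small total variation, \eqref{eu} generates a Lipschitz semigroup \cite{Bbook,BL}. Entropy solutions were first identified with its trajectories under extra regularity conditions, such as tame variation \cite{BLF}. Bressan and Guerra \cite{BGu} removed these conditions for solutions that stay in the domain of the semigroup; see also \cite{BDL}. Small BV solutions are unique even among large solutions with strong traces. This was proved in \cite{CKV} for $2\times2$ systems and in \cite{CV} for \eqref{eu}; see \cite{CFK} for quantitative estimates.

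Much less is known for large data. Under suitable stability conditions on the large waves, local solutions were constructed in \cite{Sch}, and Lipschitz flows in \cite{BC,Lew,LT}. The corresponding uniqueness statements concern solutions already known to remain small BV perturbations of a given wave pattern. The definition of entropy solution does not provide this information. Without it, the entropy method of DiPerna \cite{DiP} yields uniqueness when one of the solutions is a Riemann solution, or is piecewise Lipschitz \cite{CFL}. Large BV solutions of the $2\times2$ isothermal system are treated in \cite{Ch}. To our knowledge, it has remained open whether two BV entropy solutions of \eqref{eu} with the same large initial data must coincide.

We show that they do, provided that
\begin{equation}\label{gam}
\gamma>\gamma_*\doteq\frac{2}{12\sqrt2-15}=1.0149\ldots
\end{equation}
The difficulty is concentrated near a large jump of the data, say at $(t,x)=(0,0)$. In a neighborhood of this point we construct domains $\D_t$ and evolution operators $\PP_{t,\tau}$, for $0<\tau\le t$. The proof then has three parts.
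\begin{itemize}
\item[(i)] Every entropy solution satisfies $U(t)\in\D_t$. To see this, we approximate $U$ by front tracking solutions whose shocks move at artificial speeds. This device comes from \cite{CKV,CV}. Here it is made to work in the presence of large shocks, large rarefactions and a large contact.
\item[(ii)] For some $\theta<1$ one has
\begin{equation}\label{lip0}
\|\PP_{t,\tau}\psi-\PP_{t,\tau}\vp\|_{\LL^1}\le C\,(t/\tau)^\theta\,\|\psi-\vp\|_{\LL^1}.
\end{equation}
\item[(iii)] Every entropy solution with $U(t)\in\D_t$ satisfies $U(t)=\PP_{t,\tau}U(\tau)$. For this we use the idea of \cite{BGu}: tangency to the flow has to be checked only at the Lebesgue points of countably many local variation functions, and the entropy controls what these functions miss. No estimate on the artificial speeds in (i) is then required, beyond their boundedness.
\end{itemize}
Two solutions with the same data are at distance $O(\tau)$ at time $\tau$. Letting $\tau\to0$ in \eqref{lip0}, we conclude that they coincide. A singular Lipschitz constant is used in a similar way in \cite{BMV}, for small $\LL^\infty$ data. Here it lets us dispense with the $\LL^1$ stability condition of \cite{Lew,LT}. We only need wave strengths to be damped by repeated reflections, as in \cite{Sch}.

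The solutions we consider satisfy the following conditions.
\begin{itemize}
\item[\bf(A1)] {\bf(Conservation)} {\it The map $t\mapsto U(t,\cdot)$ is continuous from $[0,T]$ into $\LL^1_{loc}$. The values of $U$ lie in a compact subset of $\Omega$, and \eqref{eu} holds in the sense of distributions.}
\item[\bf(A2)] {\bf(Entropy inequality)} {\it One has $S(U)_t\ge0$ in the sense of distributions.}
\item[\bf(A3)] {\bf(One-sided limits)} {\it For a.e.~$t$, the function $U(t,\cdot)$ has a left and a right limit at every point.}
\end{itemize}
Notice that (A3) holds for every function in $BV_{loc}(\,]0,T[\,\times\R)$.

\begin{theorem}\label{t:1}
Assume \eqref{gam}. Let $U,\widetilde U$ satisfy {\rm(A1)--(A3)}, with the same initial data. If $U(t,\cdot)$ has finite total variation for every $t\in[0,T[\,$, then $U=\widetilde U$.
\end{theorem}

No uniform bound on the variation is assumed. By \cite{Wa}, the result carries over to Eulerian coordinates. Sections~\ref{s:2} and~\ref{s:3} contain the estimates on single fronts and on front tracking solutions. The theorem is proved in Section~\ref{s:4}, and Section~\ref{s:5} discusses its consequences and its limits.

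\section{Preliminary lemmas}\label{s:2}

We fix a compact convex set $K\subset\Omega$ and a compact set $K_0$ in its interior, containing all the states under consideration. Positive constants are denoted by $c,C$. The characteristic speeds are $\lambda_1=-Z$, $\lambda_2=0$, $\lambda_3=Z$, with $Z=\sqrt{\gamma p/v}$. The symmetry $(x,u)\mapsto(-x,-u)$ exchanges families 1 and 3, so we state most facts for the first family only.

We recall some classical facts \cite[Ch.~18]{Sm}. An entropy admissible jump $(U^-,U^+)$ with zero speed is a contact, across which $u$ and $p$ are continuous. If its speed $s$ is negative, it is a 1-shock. In this case $p^+>p^-$, $S^+>S^-$, $\lambda_1(U^+)<s<\lambda_1(U^-)$, and
\begin{equation}\label{hug}
u^--u^+=\phi(p^+)\doteq(p^+-p^-)\sqrt{\frac{2v^-}{A}},\qquad v^+=v^-\frac BA,\qquad s=-\sqrt{\frac{A}{2v^-}},
\end{equation}
where $A=(\gamma+1)p^++(\gamma-1)p^-$ and $B=(\gamma-1)p^++(\gamma+1)p^-$. The {\it reflection coefficient} of the shock is
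\[
\chi\doteq\frac{|m-1|}{m+1},\qquad m\doteq Z(U^+)\,\phi'(p^+).
\]

\begin{lemma}\label{l:ref}
If \eqref{gam} holds, then $\chi<1/\sqrt2$ for every shock.
\end{lemma}

\begin{proof}
By \eqref{hug}, $m^2=\gamma p^+(1+y)^2/(2B)$, with $y=2\gamma p^-/A\le\min\{1,\,2p^-/p^+\}$. Since $B\le2\gamma p^+$, we have $m\ge1/2$. Since $(1+y)^2\le1+3y$, we have
\[
m^2\le\frac{\gamma(p^++6p^-)}{2B}\le\max\Big\{\frac{\gamma}{2(\gamma-1)},\,3\Big\}<(3+2\sqrt2)^2 .
\]
The last inequality is equivalent to \eqref{gam}. These two bounds give $\chi<1/\sqrt2$.
\end{proof}

The function $\eta=-S$ is a strictly convex entropy with zero flux. The relative entropy and its flux with respect to a state $U_\circ$ are given by
\begin{equation}\label{rel}
\begin{aligned}
e_\circ\,\eta(U|U_\circ)&=e-e_\circ+p_\circ(v-v_\circ)+\tfrac12(u-u_\circ)^2-e_\circ(S-S_\circ),\\
e_\circ\,q(U|U_\circ)&=(p-p_\circ)(u-u_\circ).
\end{aligned}
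\end{equation}
On $K\times K$, the quantity $\eta(U|U_\circ)$ is comparable with $|U-U_\circ|^2$. We let $\Lambda>\max_KZ$ be any constant such that $|q|\le\Lambda\eta$ there, and we set $F(U|U_\circ;s)=q(U|U_\circ)-s\,\eta(U|U_\circ)$.

Let $U$ satisfy (A1)--(A3), and let $x(\cdot)$ be a Lipschitz curve. Take test functions concentrating on the curve and use dominated convergence. For a.e.~$t$, the traces $U^\pm=U(t,x(t)\pm)$ then satisfy the Rankine--Hugoniot equations with speed $\dot x$, together with
\begin{equation}\label{jump}
F(U^+|U_\circ;\dot x)-F(U^-|U_\circ;\dot x)=\dot x\,(S^+-S^-)\le0\qquad\text{for every }U_\circ .
\end{equation}
Now let $\psi$ and $a>0$ be piecewise constant, with jumps along finitely many ordered Lipschitz curves $x_\alpha(\cdot)$. Let $J(t)$ be an interval whose endpoints move inward with speed $\Lambda$. The same argument gives
\begin{equation}\label{bal}
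\frac d{dt}\int_{J(t)}a\,\eta(U|\psi)\,dx\le\sum_{x_\alpha\in J(t)}D_\alpha,\qquad
D\doteq a^+F(U^+|\psi^+;\dot x)-a^-F(U^-|\psi^-;\dot x).
\end{equation}
We first estimate $D$ at fronts that are not shocks; compare \cite{CFL,CV}.

\begin{lemma}\label{l:easy}
Let $a^\pm=e(\psi^\pm)$ and $|\dot x|\le\Lambda$. Then $D\le C|\psi^+-\psi^-|$. Moreover:
\begin{itemize}
\item[(i)] If $\psi^\pm$ are joined by a rarefaction and $\dot x$ lies between their characteristic speeds, then $D\le C|\psi^+-\psi^-|^2$.
\item[(ii)] If $\dot x=0$ and $\psi^\pm$ have the same pressure $p_\circ$, then $D=-(p(U^-)-p_\circ)\,(u(\psi^+)-u(\psi^-))$. In particular, $D=0$ at a contact.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{jump} we can replace $U^+$ with $U=U^-$. The general bound and (ii) follow from \eqref{rel}. Let $U_\circ$ move along a rarefaction curve, with characteristic speed $\lambda$. Then $dS_\circ=0$, $du_\circ=-\lambda\,dv_\circ$ and $dp_\circ=\lambda\,du_\circ$. Regarding $p$ as a function of $(v,S)$, we find
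\[
d(e_\circ q)-\lambda\,d(e_\circ\eta)=-\big[p-p_\circ-p_v(U_\circ)(v-v_\circ)-p_S(U_\circ)(S-S_\circ)\big]\,du_\circ .
\]
The bracket is nonnegative because $p=(\gamma-1)\exp(S-\gamma\ln v)$ is convex. The velocity increases from left to right across a rarefaction, and $|\lambda-\dot x|\le C|\psi^+-\psi^-|$. Integration gives (i).
\end{proof}

For shocks we need the weighted contraction property. It is due to Leger, Kang and Vasseur \cite{KV,LV} for a fixed shock, and to Golding, Krupa and Vasseur \cite{GKV} for small shocks. We prove the uniform version used below.

\begin{lemma}\label{l:shift}
Fix a 1-shock $(L_0,R_0)$ with states in $K_0$. There exist $a_0,\delta_0>0$ with the following property. Let $(L,R)$ be a 1-shock with states in $K_0$, let $a>1$, and assume one of the conditions
\[
\text{\rm(i)}\quad |L-L_0|+|R-R_0|\le\delta_0,\quad a\ge a_0;\qquad\qquad
\text{\rm(ii)}\quad |R-L|/\delta_0\le a-1\le\delta_0 .
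\]
Then, for every $U$ satisfying {\rm(A1)--(A3)} and every starting point, there is a Lipschitz curve with $-\hat\lambda\le\dot x\le-c_0$ such that
\begin{equation}\label{D}
D=F(U^+|R;\dot x)-a\,F(U^-|L;\dot x)\le0\qquad\text{for a.e.~}t .
\end{equation}
Here $c_0=\frac12\min_KZ$. The constant $\hat\lambda>\max_KZ$ depends only on $K,K_0,L_0,R_0$ and on an upper bound for $(a-1)/|R-L|$.
\end{lemma}

\begin{proof}
{\bf 1.} Normalize the first eigenvector by $\eta''(r_1,r_1)=1$ and $\beta\doteq\nabla\lambda_1\cdot r_1>0$. Unless indicated, these quantities are evaluated at $L$. Parametrize the 1-Hugoniot curves and their speeds as
\[
H(U,k)=U-kr_1(U)+O(k^2),\qquad s(U,k)=\lambda_1(U)-\tfrac12\beta(U)k+O(k^2),\qquad k\ge0,
\]
and let $R=H(L,\sigma)$. Set $\mu(U,k)=s(U,k)\,[S(H(U,k))-S(U)]$. Differentiating the Rankine--Hugoniot equations and using $\nabla S\,Df=0$, we get
\begin{equation}\label{mu}
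\partial_k\mu=\partial_ks\cdot\eta(U|H(U,k)),\qquad \mu(U,k)=-\tfrac1{12}\beta(U)k^3+O(k^4).
\end{equation}
Write $U=L+zr_1+y$, with $y$ in the span of $r_2,r_3$, and let $d=|U-L|$. The eigenvectors are orthogonal for $\eta''$. Hence
\begin{equation}\label{aff}
\eta(U|R)-\eta(U|L)=\eta(L|R)+\sigma z+O(\sigma^2d).
\end{equation}
The quadratic part of $F(U|L;\lambda_1(U))$ is $\frac12\eta''((Df-\lambda_1)y,y)$, which is positive definite in $y$. Its cubic part at $y=0$ is $\beta z^3/3-\beta z^3/2$. For $d$ small and $s\le\lambda_1(U)$ we thus have
\begin{equation}\label{low}
F(U|L;s)\ge c|y|^2+c\,(\lambda_1(U)-s)\,d^2-\tfrac16\beta z^3-Cz^4 .
\end{equation}

\step2 Define $\tilde\eta=a\eta(\cdot|L)-\eta(\cdot|R)$, $\tilde q=aq(\cdot|L)-q(\cdot|R)$, and the convex set $\Pi=\{U\in K:\tilde\eta(U)\le0\}$. We reduce the lemma to the following claim.
\begin{itemize}
\item[\bf(C)] {\it One has $F(U^+|R;s)\le aF(U^-|L;s)$ for every 1-shock $(U^-,U^+)$ of speed $s$ with $U^-\in\Pi$, $U^+\in K$. This includes the trivial shocks $U^+=U^-$, $s=\lambda_1(U^-)$.}
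\end{itemize}
Assume (C). The trivial shocks give $\tilde q-\lambda_1\tilde\eta\ge0$ on $\Pi$. There is a point $U_0\in K$ with $\tilde\eta(U_0)\le-c|R-L|$. In case (i) we take $U_0=L$. In case (ii) we take $U_0=L+c'r_1$ with $c'>0$ small, and use \eqref{aff}. Given $U\in K\setminus\Pi$, let $U_1$ be the zero of $\tilde\eta$ on the segment $[U_0,U]$. Convexity gives $\tilde\eta(U)\ge c|R-L||U-U_1|$. Since $\tilde q(U_1)\ge0$, we also have $\tilde q(U)\ge-C|R-L||U-U_1|$. Hence $\tilde q+\hat\lambda\tilde\eta\ge0$ on $K\setminus\Pi$, for $\hat\lambda$ large.

Let $x(\cdot)$ be a Filippov solution \cite{Fil} of the equation
\[
\dot x=-c_0\quad\text{if }U(t,x)\in\Pi,\qquad\qquad \dot x=-\hat\lambda\quad\text{otherwise}.
\]
If $U^+=U^-$, then $D=-(\tilde q-\dot x\tilde\eta)(U^-)$. This is nonpositive, because $\dot x=-c_0>\lambda_1$ where $\tilde\eta<0$, and $\dot x=-\hat\lambda$ where $\tilde\eta>0$. If $U^+\ne U^-$, the traces form a 1-shock. Then $\dot x>-\hat\lambda$, so at least one trace lies in $\Pi$. If $U^-\in\Pi$ we apply (C). If $U^+\in\Pi$, then \eqref{jump} and $\dot x>\lambda_1(U^+)$ give $D\le-(\tilde q-\dot x\tilde\eta)(U^+)\le0$.

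\step3 Suppose that (C) fails along a sequence with $a\to\infty$ and $(L,R)\to(L_0,R_0)$. We apply the notation of step 1 to $U^-$. Since $U^-\in\Pi$, we have $ad^2\le C$, and \eqref{low} gives $\liminf aF(U^-|L;s)\ge0$. Any limit $k$ of the shock parameters therefore satisfies
\[
g(k)\doteq F\big(H(L_0,k)\,|\,R_0;\,s(L_0,k)\big)\ge0 .
\]
By \eqref{jump} and \eqref{mu}, $g'=\partial_ks\cdot[\eta(L_0|H)-\eta(L_0|R_0)]$, where $\partial_ks<0$. Setting $h(\xi)=\xi-1-\ln\xi$ and using the subscript $0$ for $L_0$, along the shock curve we have
\[
\eta(L_0|H)=h\Big(\frac{e_0}{e}\Big)+(\gamma-1)\,h\Big(\frac{v_0}{v}\Big)+\frac{\gamma-1}2\Big(1-\frac{p_0}p\Big)\Big(\frac{v_0}v-1\Big).
\]
This has positive derivative for $k>0$, because $p,e$ increase and $v$ decreases. Hence $g$ attains its maximum value $0$ only at $H=R_0$, and the maximum is nondegenerate. It follows that $U^+\to R_0$.

The function $(U,k)\mapsto F(H(U,k)|R;s(U,k))$ vanishes with its gradient at $(L,\sigma)$, and is uniformly concave in $k$ nearby. Thus $F(U^+|R;s)\le Cd^2$. By \eqref{low} and the Lax inequalities, $aF(U^-|L;s)\ge c\,ad^2$. This is a contradiction for large $a$.

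\step4 Suppose that (C) fails along a sequence with $a\to1$ and $N\doteq(a-1)/\sigma\to\infty$. By \eqref{aff}, the condition $U^-\in\Pi$ gives $N\eta(U^-|L)\le z+C\sigma$. Since $N\sigma\to0$, we get $d\to0$ and, along a subsequence, $Nz\to\ell\in[0,2]$. Let $U^+=H(U^-,k)$ and $j=k-\sigma$. Since $D=\mu(U^-,k)+o(1)$ is positive, $k\to0$.

We expand the smooth function $D_0=F(U^+|R;s)-F(U^-|L;s)$ in the variables $(z,y,j,\sigma)$. By \eqref{jump},
\[
\begin{aligned}
D_0={}&\mu(U^-,k)-\mu(L,\sigma)-\big(s-s(L,\sigma)\big)\,\eta(L|R)\\
&+\big(\nabla\eta(L)-\nabla\eta(R)\big)\cdot\big(f(U^-)-f(L)-s(U^--L)\big).
\end{aligned}
\]
There are no terms of degree less than three, and $D_0-\mu(U^-,k)$ is divisible by $\sigma$. Moreover, $D_0$ and its gradient vanish on the line where $\zeta\doteq|z|+|y|+|j|=0$. The cubic part is
\[
-\beta\Big[\frac{kj^2}{12}+\sigma\Big(\frac{j^2}6-\frac{jz}2+\frac{z^2}2\Big)\Big]+O(\sigma|y|\zeta).
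\]
The remainder is $O(\sigma^2\zeta^2)$ for $\zeta\le\sigma$, and $O(k^3\zeta+\sigma\zeta^3)$ for $\zeta\ge\sigma$. In both cases it is $o(kj^2+\sigma\zeta^2)$. Now $D=D_0-N\sigma F(U^-|L;s)$. By \eqref{low}, the term $cN\sigma|y|^2$ absorbs the errors containing $y$, and
\begin{equation}\label{Dfin}
-\frac D\beta\ge\big(1-o(1)\big)\frac{kj^2}{12}+\sigma\Big[\frac{j^2}6-\frac{jz}2+\Big(\frac12-\frac\ell6\Big)z^2-o(1)(j^2+z^2)\Big].
\end{equation}
If $\ell=0$, the quadratic form is positive definite. If $\ell>0$, then $z/\sigma\to+\infty$, and the coefficient of $z^2$ is at least $1/6$. For $j\le z/4$ we have $jz/2\le z^2/8$. For $j>z/4$ we have $\sigma jz=o(kj^2)$. In all cases the right side of \eqref{Dfin} is eventually nonnegative, a contradiction.
\end{proof}

\begin{lemma}\label{l:rp}
Let $U$ satisfy {\rm(A1)--(A3)}, with data $\bar U\in BV$.
\begin{itemize}
\item[(i)] At every point $y$, the Riemann problem with data $\bar U(y\pm)$ has a solution without vacuum.
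\item[(ii)] If $\bar U$ consists of a single admissible shock or contact, then $U$ is the corresponding traveling wave.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $y=0$. Follow the 1-rarefaction curve from the left state and the 3-rarefaction curve from the right state, down to a small pressure $p_\circ<\inf p(U)$. If the Riemann problem has no solution without vacuum, the velocities thus reached satisfy $u_-\le u_+$ \cite[Ch.~18]{Sm}. Enlarge $K_0$ and $K$ to contain these curves. Let $\psi$ consist of the two centered rarefactions, split into jumps of size at most $\nu$, and of a stationary jump at $x=0$. By \eqref{bal} and Lemma~\ref{l:easy},
\[
\int_{|x|<\Lambda t}|U(t)-\psi(t)|^2\,dx\le o(t)+C\nu t\qquad\text{as }t\to0 .
\]
But $\psi$ has pressure $p_\circ$ in a cone around $x=0$, so the left side is at least $ct$, with $c$ independent of $\nu$. This is impossible for small $\nu$.

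(ii) By \eqref{bal}, together with Lemma~\ref{l:shift} or Lemma~\ref{l:easy}, $U$ takes the two given values on the two sides of a Lipschitz curve. The Rankine--Hugoniot equations determine this curve.
\end{proof}

The next two estimates are taken from \cite[Lemma 2.2 and Section 3]{BGu}. We recall the proofs, which do not require small variation.

\begin{lemma}\label{l:bg}
Let $J(t)=\,]a+\Lambda t,\,b-\Lambda t[\,$. Let $U$ satisfy {\rm(A1)--(A2)} for $t\ge\tau$, $x\in J(t)$, and set $\W(t)=\tv\{U(t);J(t)\}$. Then
\begin{equation}\label{bg1}
\int_{J(\tau+h)}|U(\tau+h)-U(\tau)|\,dx\le Ch\,\W(\tau).
\end{equation}
Let $U^\flat$ solve $U^\flat_t+Df(U_\circ)U^\flat_x=0$ with $U^\flat(\tau)=U(\tau)$, where $U_\circ$ is the right limit of $U(\tau)$ at the midpoint of $J(\tau)$. If $\W$ is bounded, then
\begin{equation}\label{bg2}
\int_{J(\tau+h)}|U-U^\flat|(\tau+h)\,dx\le C\int_\tau^{\tau+h}\W(t)\big(\W(t)+\W(\tau)\big)\,dt+o(h).
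\end{equation}
\end{lemma}

\begin{proof}
Cut $J(\tau+h)$ into intervals $J_k$ of length $\Lambda h$, the last one possibly shorter. Let $J_k'$ be $J_k$ enlarged by $\Lambda h$ on each side. Apply \eqref{bal} with a constant $\psi$, equal to a value of $U(\tau)$ in $J_k$. By Cauchy's inequality, the integral over $J_k$ is at most $Ch\tv\{U(\tau);J_k'\}$. Summing over $k$ gives \eqref{bg1}.

The difference $U-U^\flat$ solves the linear system with source $-(f(U)-Df(U_\circ)U)_x$. On $J(t)$, this is a measure of mass at most $C\W(t)\sup_{J(t)}|U(t)-U_\circ|$. By $\LL^1$ continuity, the supremum is at most $\W(t)+\W(\tau)+o(1)$ as $t\to\tau$. Duhamel's formula gives \eqref{bg2}.
\end{proof}

Our last lemma is a form of the basic estimate of \cite{BL}, written with an averaged matrix as in \cite{HL}. Given two states $\psi,\vp$, let $\widehat U$ be the state whose variables $v,u,p$ are the arithmetic means of theirs. Since $E$ and $pu$ are quadratic in these variables,
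\[
f(\vp)-f(\psi)=Df(\widehat U)(\vp-\psi).
\]
Set $\widehat Z=Z(\widehat U)$ and $\lambda_i(\psi,\vp)=\lambda_i(\widehat U)$. For a shock or a contact, this is the Rankine--Hugoniot speed. For a rarefaction, it lies strictly between the two characteristic speeds. With $\Delta$ denoting the increment from $\psi$ to $\vp$, the components of $\vp-\psi$ along the eigenvectors of $Df(\widehat U)$ are
\begin{equation}\label{z}
z_1=\tfrac12(\widehat Z\Delta u-\Delta p),\qquad z_2=\Delta v+\widehat Z^{-2}\Delta p,\qquad z_3=\tfrac12(\widehat Z\Delta u+\Delta p).
\end{equation}
From now on the $r_i$ are normalized accordingly, so that $\nabla\lambda_i\cdot r_i>0$ for $i=1,3$. The {\it size} $\sigma$ of a wave is its jump in $p$ for families 1 and 3, and its jump in $v$ for family 2. Its {\it strength} is $|\sigma|$.

\begin{lemma}\label{l:L1}
There is $\kappa_0$ such that the following holds for small $\ve$. Let $\psi,\vp^-,\vp^+\in K$ be within distance $\ve$ of each other. Let $\vp^\pm$ be joined by a $k$-wave of size $\sigma$, and set $s=\lambda_k(\vp^-,\vp^+)$. Let $z_i^\pm,\lambda_i^\pm$ correspond to the pairs $(\psi,\vp^\pm)$. Consider weights $0<W_i^\pm\le\overline W$ such that:
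\begin{itemize}
\item[(a)] $\sgn(i-k)\,(W_i^--W_i^+)\ge\kappa_0\overline W|\sigma|$ for $i\ne k$;
\item[(b)] if $k\ne2$, then $W_k^\pm\ge\kappa_0\overline W|\sigma|$;
\item[(c)] if $k\ne2$ and $z_k^-z_k^+>0$, then $\kappa_0\overline W|\sigma|\le\sgn(z_k^\pm)\,(W_k^+-W_k^-)\le\overline W|\sigma|/\ve$.
\end{itemize}
Set $\vartheta=\sigma^2$ for a rarefaction and $\vartheta=0$ otherwise. Then
\begin{equation}\label{Ei}
\sum_{i=1}^3E_i\le C\,\overline W\vartheta,\qquad E_i\doteq W_i^+|z_i^+|(\lambda_i^+-s)-W_i^-|z_i^-|(\lambda_i^--s).
\end{equation}
\end{lemma}

\begin{proof}
We can assume $\overline W=1$. Set $\beta_i^\pm=(\lambda_i^\pm-s)z_i^\pm$, $X=|\beta_k^+|+|\beta_k^-|$ and $Y=\sum_{i\ne k}(|\beta_i^+|+|\beta_i^-|)$. We have
\[
\sum_i(\beta_i^+r_i^+-\beta_i^-r_i^-)=f(\vp^+)-f(\vp^-)-s(\vp^+-\vp^-)=O(\vartheta).
\]
Hence $|\beta_i^+-\beta_i^-|\le C\mathcal E$, where $\mathcal E=|\sigma|(X+Y)+\vartheta$. By (a),
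\[
\sum_{i\ne k}E_i\le-\tfrac12\kappa_0|\sigma|Y+C\mathcal E .
\]
If $k=2$, then $X=E_k=0$ and we are done. Otherwise, the mean value theorem and genuine nonlinearity give
\begin{equation}\label{gnl}
\lambda_k^\pm-s=\lambda_k(\psi,\vp^\pm)-\lambda_k(\vp^\mp,\vp^\pm)=-c^\pm z_k^\mp+O(Y),\qquad c\le c^\pm\le C .
\end{equation}
If $z_k^-z_k^+>0$, it follows that $\beta_k^++\beta_k^-\le-X+C\ve Y$. Then (c) yields $E_k\le-\frac12\kappa_0|\sigma|X+C\mathcal E$.

If $z_k^-z_k^+\le0$, then $|z_k^\pm|\le C|\sigma|$. For a rarefaction, \eqref{gnl} gives $|E_k|\le X\le C(\vartheta+|\sigma|Y)$. For a shock we have $z_k^+\le0\le z_k^-$, and \eqref{gnl} with (b) gives $E_k\le-\kappa_0|\sigma|X+C|\sigma|Y$. In all cases \eqref{Ei} holds for $\kappa_0$ large.
\end{proof}

\section{Front tracking near a large Riemann solution}\label{s:3}

Fix a Riemann solution $\RR(x/t)$ without vacuum, with constant states $\omega_0,\omega_1,\omega_2,\omega_3$. Its contact lies at $x=0$. We give all definitions for the left half $x<0$, the right half being its mirror image. There are two cases.
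\begin{itemize}
\item[\bf(S)] The states $\omega_0,\omega_1$ are joined by a shock, with speed $s_*$ and reflection coefficient $\chi$.
\item[\bf(R)] They are joined by a rarefaction, possibly of zero strength.
\end{itemize}
We write $Z_*=Z(\omega_1)$. By Lemma~\ref{l:ref}, we can fix $b>0$ and $\rho>1$ such that
\begin{equation}\label{b}
\sqrt2\,\rho\,b<1,\qquad\qquad \rho\chi<b\quad\text{for each shock in }\RR .
\end{equation}

\medskip\noindent{\bf Configurations.} A {\it configuration} $\psi$ is a finite ordered list of fronts separating constant states. Several fronts may occupy the same point. The {\it principal} fronts are a contact at $x=0$, possibly of zero size, and in each half:
\begin{itemize}
\item one large shock, in case (S);
\item a set of rarefaction fronts of the family of the large wave, called {\it fan fronts}, in case (R).
\end{itemize}
All other fronts are {\it weak}. A weak front is a shock, a contact, a rarefaction front, or an arbitrary {\it nonphysical} jump, whose strength is $|\psi^+-\psi^-|$. Nonphysical fronts belong to family 0 in the left half and to family 4 in the right half.

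Each configuration carries an integer $n\ge1$, and each front has a {\it generation} $g$. One has $g=0$ for principal fronts, $g=n$ for nonphysical ones, and $0\le g<n$ for the others. In case (R), $G$ denotes the total strength of the fan fronts between a given point or front and the principal contact.

\medskip\noindent{\bf Motion.} The {\it nominal speed} of a physical $k$-front is $\lambda_k(\psi^-,\psi^+)$. Nonphysical fronts move away from $x=0$ with speed $2\hat\lambda$, where $\hat\lambda>\max_KZ$. In a {\it nominal} evolution, all physical fronts have their nominal speed. In a {\it steered} evolution, shocks may instead follow any Lipschitz curves with $c_0\le|\dot x|\le\hat\lambda$, in their natural direction. We take $\Lambda>2\hat\lambda$.

\medskip\noindent{\bf Interactions.} Two fronts {\it approach} if the left one has the higher family, or if they belong to the same family and one is a shock. Adjacent fronts which do not approach never exchange their order. When two adjacent approaching fronts occupy the same point, we proceed as follows.

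If both are physical, we solve the Riemann problem exactly. A principal shock or contact is continued by the outgoing wave of its family, and the weak front that hits it ends there. In the other interactions, an outgoing wave of the same family and kind (shock, contact or rarefaction) as an incoming front continues that front. If two shocks merge, the one of lower generation is continued. A continued front keeps its generation and is not split. The remaining outgoing waves are new weak fronts, whose generation is one plus the larger incoming generation. New rarefactions are split into fronts of strength at most $1/n$. New fronts of generation $n$ are at once relabeled as nonphysical.

If one front is nonphysical, the two cross. The physical front keeps its family and size, and the middle state is adjusted accordingly.

Multiple collisions are resolved as successive binary interactions, all at the same time.

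\medskip\noindent{\bf The interaction functional.} In the spirit of \cite{Sch,LT}, we give a weak front of family $i$ the weight $Z_*^{-1/2}w_i$, where
\[
\begin{array}{l|cccc}
&w_0&w_1&w_2&w_3\\ \hline
\text{(S), left of the principal shock}&\delta^3&1/\delta&1/\delta&1/\delta\\
\text{(S), right of the principal shock}&\delta^2&b&\delta&1\\
\text{(R)}&\delta^2\exp(-\kappa G)&b&\exp(\kappa G)&\exp(\kappa G)
\end{array}
\]
Let $V$ be the weighted sum of $\rho^{g_\alpha}|\sigma_\alpha|$ over all weak fronts. Let $Q$ be the sum of $\rho^{g_\alpha+g_\beta}|\sigma_\alpha\sigma_\beta|$ over the pairs of weak fronts where the family of the left one is at least that of the right one. Set $\Upsilon=V+C_0Q$. The constants $\delta,\kappa,C_0$ are chosen below.

We call $\psi$ an {\it $\ve$-configuration at time $t$} if:
\begin{itemize}
\item[(C1)] $\Upsilon\le\ve$, and all rarefaction fronts have strength at most $\ve$;
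\item[(C2)] the states $\psi(\pm\infty)$, the sizes of the principal shocks and the total strengths of the fans differ from those in $\RR$ by at most $\ve$;
\item[(C3)] each principal front, with position $x_\alpha$ and nominal speed $s_\alpha$, satisfies $|x_\alpha-ts_\alpha|\le\ve t$.
\end{itemize}
In case (S), conditions (C1)--(C2) place the states on the two sides of the principal shock within $C\ve$ of $\omega_0$ and $\omega_1$. In case (R), they place each state within $C\ve$ of the point of the rarefaction curve where $p=p(\omega_1)+G$. Adding (C3), in case (R) we get
\begin{equation}\label{fan}
\big|G(x)+p(\omega_1)-p(\RR(x/t))\big|+\big|\psi(x)-\RR(x/t)\big|\le C\ve\qquad(x<0,\ t>0).
\end{equation}

\begin{lemma}\label{l:ft}
For small $\ve$, a steered evolution starting from an $\ve$-configuration has finitely many interactions, and the following holds.
\begin{itemize}
\item[(i)] Conditions {\rm(C1)--(C3)} remain valid with $C\ve$ in place of $\ve$, except possibly {\rm(C3)} for principal shocks. For a nominal evolution there is no exception.
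\item[(ii)] At each interaction, $\Upsilon$ decreases by at least $c\I$, where $\I$ is defined in \eqref{I} below. The total strength of the weak fronts of each family and kind at the interaction point increases by at most $C\I$. The size of a principal shock or fan front changes by at most $C\I$.
\item[(iii)] If the initial rarefaction fronts have strength at most $\nu_0$, all later ones have strength at most $C(\nu_0+1/n)$. The total strength of the nonphysical fronts is at most $C\rho^{-n}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1.} Two given fronts interact at most once. A new front of generation $g+1$ comes from an interaction of two fronts of generation at most $g$. Each interaction creates finitely many fronts, and no generation exceeds $n$. By induction on $g$, the numbers of fronts and interactions are finite.

\step2 We argue by induction on the interactions, assuming that (C1)--(C2) have held so far with $C\ve$. Let a weak front $\sigma$ meet a front $\sigma'$. Define
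\begin{equation}\label{I}
\I=\begin{cases}
|\sigma|&\text{if $\sigma'$ is a principal shock or the principal contact},\\
\min\{|\sigma|,|\sigma'|\}&\text{if $\sigma'$ is a fan front of the same family as $\sigma$},\\
|\sigma\sigma'|&\text{otherwise}.
\end{cases}
\end{equation}
When both fronts are small, the sizes in each family are conserved up to $O(|\sigma\sigma'|)$ \cite[Ch.~7]{Bbook}. When one is large, the solution of the Riemann problem is a $C^2$ function of the data. This gives the last two assertions in (ii).

We need two sharp constants. Let a 1-front hit the principal shock from the right. Call $X$ the change in the size of the shock and $Y$ the size of the outgoing 3-wave. To first order, $X+Y=\sigma$ and $-mX+Y=-\sigma$. Hence
\begin{equation}\label{r1}
|Y|\le(\chi+C\ve)|\sigma| .
\end{equation}
Next, let a 3-front hit the principal contact. Set $Z_-=Z(\omega_1)$, $Z_+=Z(\omega_2)$, and call $X,Y$ the sizes of the outgoing waves of families 1 and 3. To first order, $X+Y=\sigma$ and $Y/Z_+-X/Z_-=\sigma/Z_-$. Hence
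\begin{equation}\label{r2}
\frac{|X|}{\sqrt{Z_-}}+\frac{|Y|}{\sqrt{Z_+}}\le\Big(\frac{|Z_+-Z_-|+2\sqrt{Z_+Z_-}}{Z_++Z_-}+C\ve\Big)\frac{|\sigma|}{\sqrt{Z_-}}\le(\sqrt2+C\ve)\frac{|\sigma|}{\sqrt{Z_-}}\,.
\end{equation}

\step3 Set $\widehat\I=\rho^{g+g'}\I$, where $g,g'$ are the incoming generations. For small $\delta$, relabeling a front as nonphysical does not increase $V$. The change of $G$ alters the contribution to $V$ of the uninvolved fronts by $O(\ve\I)$. Apart from the possible loss of the interacting pair, $Q$ increases by at most $C\ve\widehat\I$.

If both fronts are weak, then $V$ increases by at most $C\widehat\I$ and $Q$ decreases by at least $\widehat\I/2$. If one front is principal, we compare the weighted strengths of the weak fronts involved, before and after. The common factor $Z_*^{-1/2}\rho^g|\sigma|$ is omitted in the first four cases.
\begin{itemize}
\item A 1-front hits the shock from the right. By \eqref{r1}, $b$ is replaced by at most $\rho(\chi+C\delta+C\ve)$.
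\item A physical front hits the shock from the left. Then $1/\delta$ is replaced by at most $C$.
\item A nonphysical front crosses the shock. Then $\delta^2$ is replaced by at most $C\delta^3$.
\item A 3-front hits the contact, where $G=0$. By \eqref{r2}, $1$ is replaced by at most $\rho b(\sqrt2+C\ve)$.
\item A front of family 0, 2 or 3 crosses a fan front. The weighted strength is multiplied by at most $(1+C|\sigma'|)\exp(-\kappa|\sigma'|)$.
\item A weak 1-shock meets a fan front. The shock loses strength $\I+O(\ve\I)$, and the new waves have strength $O(\ve\I)$.
\end{itemize}
Choose $\delta$ small, then $\kappa$ and $C_0$ large, and finally $\ve$ small. By \eqref{b}, $\Upsilon$ decreases by at least $c\widehat\I$ in every case. In particular, the sum of all amounts $\I$ is at most $C\ve$, and (C2) is preserved.

\step4 Consider a rarefaction front $\alpha$. It weakens when it meets a shock of its family. Its strength grows by a factor at most $1+C|\sigma'|$ when it crosses a front $\sigma'$ of another family. Let $A_\alpha$ be the total strength of the weak and fan fronts of other families approaching it. For suitable constants, $\ln|\sigma_\alpha|+CA_\alpha+C'\Upsilon$ is nonincreasing. This proves the first part of (iii), preserves (C1), and closes the induction. The second part of (iii) follows from the bound on $V$.

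Finally, the value of $G$ at a given fan front changes by at most $C\ve$ during the whole evolution. Hence the nominal speed of every principal front stays within $C\ve$ of its initial value. This gives (C3) for the fronts that move with nominal speed.
\end{proof}

For $\ell>0$, set
\begin{equation}\label{It}
I_t=\,]-\ell+\Lambda t,\ \ell-\Lambda t[\,,\qquad 0\le t\le t_0\doteq\frac{\ell}{2\Lambda}\,.
\end{equation}
This interval contains all principal fronts.

\begin{lemma}\label{l:stab}
There exist $\ve_1>0$ and $0<\theta<1$ such that the following holds. Let $\psi,\vp$ be nominal evolutions on $[\tau,t_0]$, $\tau>0$, which are $\ve_1$-configurations at all times. Let $\nu$ bound the strength of each rarefaction front and the total strength of the nonphysical fronts. Then
\begin{equation}\label{stab}
\|\psi(t)-\vp(t)\|_{\LL^1(I_t)}\le C\,(t/\tau)^\theta\,\|\psi(\tau)-\vp(\tau)\|_{\LL^1(I_\tau)}+C\nu t .
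\end{equation}
Moreover, let $J(t)\subset I_t$ be an interval whose endpoints move inward with speed $\Lambda$. Suppose that $J(\tau)$ has distance at least $d_0>0$ from the principal shocks of $\psi$ and from $x=0$. Then \eqref{stab} holds on $J(t)$ for $\vp(t,x)=\psi(t,x+y)$, whenever $|y|<\min\{d_0,\ve_1\tau\}$.
\end{lemma}

\begin{proof}
{\bf 1.} We write $\ve$ for $\ve_1$. In case (S), let $\Gamma(t)$ be the gap between the principal shocks of $\psi$ and $\vp$. Outside the gaps, $|\vp-\psi|\le C\ve$. As in \cite{LT}, the gaps are measured separately. With $z_i$ as in \eqref{z}, define
\[
\Phi(t)=\int_{I_t\setminus\Gamma}\sum_{i=1}^3W_i|z_i|\,dx+\int_\Gamma W_*\,dx,\qquad
W_i=t^{-\theta}Z_*^{-3/2}\,\hat w_i\,\exp\big(\kappa_2A_i+\kappa_3(\Upsilon^\psi+\Upsilon^\vp)\big),
\]
where $i\in\{1,2,3,*\}$.

For $i=1,2,3$, the quantity $A_i(x)$ is the total strength of the following weak physical fronts. First, those of $\psi$ and $\vp$ which have family $>i$ and lie to the left of $x$, or have family $<i$ and lie to its right. Second, if $i\ne2$ and $z_i(x)>0$, the $i$-fronts of $\vp$ to the left of $x$ and those of $\psi$ to its right. If $z_i(x)\le0$, the roles of $\psi,\vp$ are exchanged.

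The quantity $A_*(x)$ is the total strength of the weak fronts of $\psi$ and $\vp$ in the left half which lie to the left of $x$ with speed $>s_*$, or to its right with speed $<s_*$.

In case (R) we take
\[
\hat w_1=b\exp\big(\kappa_2\,\sgn(z_1)\,(G^\psi-G^\vp)\big),\qquad \hat w_2=\hat w_3=\exp\big(\kappa_1(G^\psi+G^\vp)\big).
\]
In case (S) we take $\hat w_i=1/\delta_1$ to the left of the gap, and $\hat w_*=\delta_1$. To the right of the gap we take
\[
\hat w_1=b\Big(1+\frac{x}{Z_*t}\Big)^{-\theta'},\qquad \hat w_2=\delta_1,\qquad \hat w_3=\Big(1-\frac{x}{Z_*t}\Big)^{-\theta'} .
\]
By the Lax inequalities, $M\doteq|s_*|/Z_*<1$. Since $\chi<b$, we can fix $0<\theta'<\theta<1$ such that
\begin{equation}\label{th}
c_1\doteq b(1-M)^{1-\theta'}-\chi(1+M)^{1-\theta'}>0
\end{equation}
for each principal shock. The remaining constants are chosen in the order $\delta_1,\kappa_1,\kappa_2,\kappa_3,\ve$.

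By \eqref{fan}, $G^\psi-G^\vp=O(\ve)$. Hence all the exponentials containing $\kappa_2$ or $\kappa_3$ equal $1+o(1)$ as $\ve\to0$. In particular, $\Phi(t)$ is comparable with $t^{-\theta}\|\psi(t)-\vp(t)\|_{\LL^1(I_t)}$. By Lemma~\ref{l:ft}(ii), for large $\kappa_3$ no weight increases at an interaction.

\step2 Between interactions, $\dot\Phi$ consists of the integral of $\sum_i|z_i|(\partial_t+\lambda_i\partial_x)W_i$ between the fronts, the terms $\sum_iE_i$ of \eqref{Ei} at the fronts, the terms at the endpoints of $I_t$, and the contribution of the gaps. Fronts traveling together are treated one at a time, by inserting intervals of zero length. The two principal contacts are treated together.

The endpoint terms are nonpositive. So is the integral. Indeed, to the right of the gap $W_1$ and $W_3$ are locally multiples of $t^{\theta'-\theta}(t\pm x/Z_*)^{-\theta'}$. Their logarithmic derivatives along speeds $\mp Z_*+O(\ve)$ equal $(\theta'-\theta+O(\ve))/t<0$. All other weights are locally multiples of $t^{-\theta}$.

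At a weak physical front outside the gaps, Lemma~\ref{l:L1} applies if $\kappa_2$ is large compared with the ratios of the weights. It also applies at a fan front. There $W_2,W_3$ are at least half of the largest weight, so (a) holds with $\kappa_1=2\kappa_0$. Then (b) and (c) hold for $\kappa_2$ large and $\ve$ small. A nonphysical front contributes at most $Ct^{-\theta}|\sigma|$, because $W_i$ jumps there only if $z_i$ changes sign. The sum of all these terms is at most $C\nu t^{-\theta}$.

\step3 At $x=0$, the differences $\Delta p,\Delta u$ are continuous. Set $y_i=z_i/\widehat Z^{1/2}$. By \eqref{z}, $y_3^2-y_1^2=\Delta p\,\Delta u$, so that $(y_1^-)^2+(y_3^+)^2=(y_3^-)^2+(y_1^+)^2$. The contribution of the principal contacts is
\[
t^{-\theta}\Big[(b+o(1))\big(|y_1^-|+|y_3^+|\big)-(1+o(1))\big(|y_3^-|+|y_1^+|\big)\Big].
\]
This is nonpositive, because $\sqrt2\,b<1$.

\step4 Consider a gap $\Gamma=[\xi,\xi']$. Let $\mathcal V$ be the total strength of the weak fronts inside it. Let $d=|\vp-\psi|(\xi-)$, and evaluate the $z_i$ at $\xi'+$. The left states of the two principal shocks differ by $O(d+\mathcal V)$. Their right states differ by $(\vp-\psi)(\xi'+)+O(\mathcal V)$. Subtracting the relations \eqref{hug} for the two shocks, we find
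\[
z_3+z_1=-(m+O(\ve))(z_3-z_1)+O(d+\mathcal V),
\]
and therefore
\begin{equation}\label{gap}
|z_3|\le(\chi+C\ve)|z_1|+C(d+\mathcal V),\qquad |z_2|+|\dot\xi'-\dot\xi|\le C(|z_1|+d+\mathcal V).
\end{equation}
By the Lax inequalities, the speed of each weak front in $\Gamma$ differs from $\dot\xi$ by at least $c$. Writing $[W_*]_\alpha$ for the jumps of $W_*$, the definition of $A_*$ gives
\[
\frac d{dt}\int_\Gamma W_*\,dx\le W_*(\xi'-)(\dot\xi'-\dot\xi)+\sum_{x_\alpha\in\Gamma}[W_*]_\alpha(\dot\xi-\dot x_\alpha)\le t^{-\theta}\delta_1\big(C|\dot\xi'-\dot\xi|-c\kappa_2\mathcal V\big).
\]
We add the two boundary terms $-\sum_iW_i|z_i|(\lambda_i-\dot\xi)$ at $\xi-$ and $\sum_iW_i|z_i|(\lambda_i-\dot\xi')$ at $\xi'+$. At $\xi-$, all three speeds exceed $\dot\xi+c$. By \eqref{th} and \eqref{gap}, the total is at most $t^{-\theta}Z_*^{-3/2}$ times
\[
-\frac c{\delta_1}\,d-\big(Z_*c_1-C\delta_1-o(1)\big)|z_1|+C(d+\mathcal V)-c\,\delta_1\kappa_2\mathcal V .
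\]
This is nonpositive for $\delta_1$ small and $\kappa_2$ large.

We have shown that $\dot\Phi\le C\nu t^{-\theta}$, which gives \eqref{stab}. For the last assertion, integrate over $J(t)$ instead of $I_t$. The bound \eqref{fan} still holds for the translate. No gap or principal contact meets $J(t)$, so steps 1 and 2 suffice.
\end{proof}

\section{Proof of the theorem}\label{s:4}

{\bf 1.} Fix a Riemann solution $\RR$ without vacuum, and let $U,\widetilde U$ satisfy (A1)--(A3). We take $K_0$ to contain their values and a neighborhood of the range of $\RR$. The main part of the proof is the following local statement.
\begin{itemize}
\item[\bf(L)] {\it There exist $\ve,\Lambda>0$, depending only on $\RR,K_0,K$, with the following property. If $U(0)=\widetilde U(0)=\bar U$ and, for some $\ell>0$,
\[
|\bar U(0-)-\omega_0|+|\bar U(0+)-\omega_3|+\tv\{\bar U;\,]-\ell,0[\,\}+\tv\{\bar U;\,]0,\ell[\,\}\le\ve,
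\]
then $U(t)=\widetilde U(t)$ on the intervals $I_t$ in \eqref{It}, for $0\le t\le t_0$.}
\end{itemize}

\step2 We construct the evolution operators. For $0<\tau\le t_0$, let $\D_\tau(\ve)$ be the set of limits in $\LL^1(I_\tau)$ of sequences of $\ve$-configurations at time $\tau$, along which $n\to\infty$ and the maximal strength of the rarefaction fronts tends to zero.

Start nominal evolutions from such a sequence. If $\ve$ is small, Lemmas~\ref{l:ft} and~\ref{l:stab} show that they converge in $\LL^1(I_t)$. The limit depends only on the limit at time $\tau$. This defines maps $\PP_{t,\tau}:\D_\tau(\ve)\to\D_t(C\ve)$ such that
\begin{equation}\label{lip}
\PP_{t,t'}\PP_{t',\tau}=\PP_{t,\tau},\qquad
\|\PP_{t,\tau}\psi-\PP_{t,\tau}\vp\|_{\LL^1(I_t)}\le C(t/\tau)^\theta\|\psi-\vp\|_{\LL^1(I_\tau)} .
\end{equation}
The errors in the conservation laws and in the entropy inequality are $O(\sigma^2)$ at a rarefaction front and $O(|\sigma|)$ at a nonphysical front. They vanish in the limit. Hence the trajectories of $\PP$ are entropy solutions with uniformly bounded variation.

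Let $U'(t)=\PP_{t,\tau}\psi$, and let the closure of $J(\tau)$ avoid $x=0$ and the large shocks of $\psi$. The last assertion of Lemma~\ref{l:stab} bounds the difference quotients of $U'(t)$ in $\LL^1$. Applying it on slightly smaller intervals, we obtain
\begin{equation}\label{tame}
\tv\{U'(t);J(t)\}\le C\,\tv\{\psi;J(\tau)\}\qquad\text{for }\tau\le t\le\min\{2\tau,t_0\}.
\end{equation}

\step3 We show that
\begin{equation}\label{dom}
U(t)\in\D_t(C\ve)\qquad\text{for all }0<t\le t_0 .
\end{equation}
Approximate $\bar U$ in $\LL^2(I_0)$ by step functions. We take them equal to $\omega_0$ and $\omega_3$ immediately to the left and right of the origin, with the other jumps of total size at most $C\ve$. Solve the Riemann problems and split the rarefactions into fronts of strength at most $1/n$. Declare the fronts at the origin principal, and give generation 0 to all fronts. For large $n$, this is a $C\ve$-configuration at time 0.

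We let it evolve as a steered solution $\psi_n$, and use the weight
\[
a(t,x)=e(\psi_n)\,a_1^{P(t,x)}\exp\big(N\Sigma(t,x)+N'\Upsilon(t)\big).
\]
Here $P$ is the number of principal shocks moving toward $x$, and $\Sigma$ is the total strength of the weak shocks moving toward $x$. Across a 1-shock $(L,R)$, the ratio $a^-/a^+$ equals $a_1e(L)/e(R)$ if the shock is principal, and $\exp(N|\sigma|)\,e(L)/e(R)$ if it is weak.

Fix $a_1$ and $N$ large. For $\ve$ small, these ratios satisfy conditions (i) and (ii) of Lemma~\ref{l:shift}, respectively, with a uniform bound on $(a^-/a^+-1)/|R-L|$. This bound determines $\hat\lambda$ and $\Lambda$, independently of $\ve$. We move each shock along the curve provided by that lemma, chosen anew after each of its interactions.

By Lemma~\ref{l:ft}(ii), for large $N'$ the weight does not increase at interactions. It stays between two positive constants. In \eqref{bal}, shocks and contacts give nonpositive terms. By Lemmas~\ref{l:easy} and~\ref{l:ft}(iii), the remaining terms add up to at most $C(1/n+\rho^{-n})$. Hence $\psi_n(t)\to U(t)$ in $\LL^2(I_t)$ for every $t\le t_0$.

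It remains to check (C3) for the principal shocks. Along a subsequence, their positions $\xi_n(\cdot)$ converge uniformly to a Lipschitz curve $\xi$, with $\xi(0)=0$. On its two sides, $U$ is within $C\ve$ of $\omega_0$ and $\omega_1$. The Rankine--Hugoniot equations give $|\dot\xi-s_*|\le C\ve$. For each $t>0$, (C3) therefore holds with $C\ve$ when $n$ is large. This proves \eqref{dom}.

\step4 By \eqref{dom} and \eqref{bg1}, $U$ has uniformly bounded variation on the intervals $I_t$, and is Lipschitz continuous in time in $\LL^1$. We now select good times, following \cite{BGu}.

By the structure theorem for BV functions, for a.e.~$\tau$ every jump of $U(\tau,\cdot)$ in $I_\tau$ is an approximate jump of $U$ as a function of two variables. It is thus a single admissible shock or contact; see \cite[Theorems 2.6 and 4.1]{Bbook} and \cite[Section 3]{BGu}. For rational $a,a'\in I_0$, consider
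\[
J^{a,a'}(t)=\,]a+\Lambda t,\ a'-\Lambda t[\,,\qquad \W^{a,a'}(t)=\tv\{U(t);J^{a,a'}(t)\},
\]
with $\W^{a,a'}=0$ when the interval is empty. These countably many functions are bounded and lower semicontinuous. Hence a.e.~$\tau$ is a Lebesgue point for all of them.

Fix $\tau\in\,]0,t_0[$ with both properties, and set $U'(t)=\PP_{t,\tau}U(\tau)$. We claim that
\begin{equation}\label{tan}
\|U(\tau+h)-U'(\tau+h)\|_{\LL^1(I_{\tau+h})}=o(h)\qquad\text{as }h\to0+.
\end{equation}

\step5 Given $\delta'>0$, let $\mathcal Y$ be the finite set formed by the origin, the large shocks of $U(\tau)$, all its jumps of size greater than $\delta'$, and the endpoints of $I_\tau$.

Let $y\in\mathcal Y\cap I_\tau$. By Helly's theorem, the rescaled functions $U(\tau+ht,y+hx)$ converge along subsequences, in $\LL^1_{loc}$ for each $t\ge0$. Every limit is a BV entropy solution whose data consist of a single admissible jump, possibly trivial. The same holds for $U'$. By Lemma~\ref{l:rp}(ii), all these limits coincide. Hence the integral of $|U-U'|(\tau+h)$ over $|x-y|\le\Lambda h$ is $o(h)$.

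Choose $r>0$ so that the variation of $U(\tau)$ on the sets $\{0<|x-y|<2r\}\cap I_\tau$, $y\in\mathcal Y$, adds up to at most $\delta'$. Apply \eqref{bg1} to both solutions. For small $h$, the regions $\Lambda h<|x-y|<r$ contribute at most $C\delta'h$ in total.

The points of $I_\tau$ at distance at least $r$ from $\mathcal Y$ form a compact set. Cover it with finitely many intervals $J^{a,a'}(\tau)$ whose closures avoid $\mathcal Y$, and for which $\W^{a,a'}(\tau)\le2\delta'$. We can arrange that no point lies in more than two of them. For small $h$, the intervals $J^{a,a'}(\tau+h)$ still cover this set.

On each interval we compare both solutions with the same function $U^\flat$, by \eqref{bg2}. For $U$ we use the Lebesgue point property, and for $U'$ we use \eqref{tame}. This gives
\[
\limsup_{h\to0+}\frac1h\int_{J^{a,a'}(\tau+h)}|U-U'|(\tau+h)\,dx\le C\,\W^{a,a'}(\tau)^2 .
\]
The sum of the right sides is at most $C\delta'\tv\{U(\tau);I_\tau\}$. Since $\delta'$ is arbitrary, \eqref{tan} follows.

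\step6 Fix $0<t\le t_0$. By \eqref{lip}, \eqref{dom} and \eqref{bg1}, the map $\tau\mapsto\PP_{t,\tau}U(\tau)\in\LL^1(I_t)$ is locally Lipschitz on $]0,t]$. By \eqref{tan}, its right derivative vanishes almost everywhere. It is therefore constant, and $U(t)=\PP_{t,\tau}U(\tau)$. Steps 3--5 apply equally to $\widetilde U$. Using \eqref{lip}, and \eqref{bg1} at time 0, we obtain
\[
\|U(t)-\widetilde U(t)\|_{\LL^1(I_t)}\le C(t/\tau)^\theta\,\|U(\tau)-\widetilde U(\tau)\|_{\LL^1(I_\tau)}\le C\,t^\theta\,\tau^{1-\theta}.
\]
Letting $\tau\to0$ proves (L).

\step7 Let $U,\widetilde U$ be as in the theorem. Let $t^*$ be the largest time such that they agree on $[0,t^*]$, and suppose that $t^*<T$. We can assume $t^*=0$, since $\bar U=U(t^*)$ has finite total variation.

At any point $y$, Lemma~\ref{l:rp}(i) gives a Riemann solution without vacuum with data $\bar U(y\pm)$. The hypothesis of (L), centered at $y$, holds for $\ell$ small. Hence the two solutions agree near $y$ for a positive time. For all large $|y|$, we can apply (L) with $\ell=1$ and with the constant Riemann solution $\bar U(+\infty)$ or $\bar U(-\infty)$. This gives a time independent of $y$. Covering the remaining compact interval with finitely many neighborhoods, we find that $U=\widetilde U$ on a strip of positive height. This contradicts the choice of $t^*$ and completes the proof. \qed

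\section{Concluding remarks}\label{s:5}

For the Euler equations, Theorem~\ref{t:1} reduces the convergence of an approximation method to bounds on its range and on its total variation. These bounds need not be small.

\begin{corollary}
Assume \eqref{gam}. Let $U_n:[0,T]\times\R\to\Omega$ take values in a fixed compact set. Suppose that $U_n(0)\to\bar U$ in $\LL^1_{loc}$ and that, for some constant $C$ and some $\ve_n\to0$,
\[
\tv\{U_n(t)\}\le C,\qquad \|U_n(t)-U_n(t')\|_{\LL^1}\le C|t-t'|+\ve_n\qquad\text{for all }t,t'\in[0,T].
\]
Suppose also that $\partial_tU_n+\partial_xf(U_n)\to0$ in distributions, and that $\liminf_n\langle\partial_tS(U_n),\phi\rangle\ge0$ for every test function $\phi\ge0$. Then the whole sequence converges in $\LL^1_{loc}$, uniformly in $t$, to the unique solution of \eqref{eu}--\eqref{id} satisfying {\rm(A1)--(A3)}.
\end{corollary}

\begin{proof}
By Helly's theorem, every subsequence has a further subsequence converging in this sense. The limit satisfies (A1)--(A3) and has finite variation at each time. By Theorem~\ref{t:1}, it does not depend on the subsequence.
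\end{proof}

Applied to exact solutions, the corollary gives continuous dependence on the data, within any family with uniformly bounded variation and values in a fixed compact set.

We do not claim that the total variation stays finite for all times. The theorem gives uniqueness for as long as it does. We also say nothing about solutions which violate (A3). Whether bounded entropy solutions have traces is a separate question, studied for $2\times2$ systems in \cite{Kr,Ta}.

The restriction \eqref{gam} enters only through Lemma~\ref{l:ref}. For every $\gamma>1$, the local statement (L) holds at each Riemann solution whose shocks satisfy $\chi<1/\sqrt2$. When $\gamma<\gamma_*$, this inequality fails for very strong shocks, and the constants in \eqref{b} cannot be chosen. Whether BV solutions are unique in that case remains open.

\end{document}
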